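\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,geometry}
\usepackage[ruled,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{A Preconditioned Homogeneous Second-Order Descent Method\\ with Optimal Oracle Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, how many gradients and Hessian-vector products are needed to find an $\epsilon$-approximate second-order stationary point of a nonconvex function on $\R^n$. A preconditioned version of the homogeneous second-order descent method (HSODM) uses
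$O(\min\{\epsilon^{-7/4}\log n,\ \epsilon^{-3/2}n^{1/3}\log^{2/3}n\})$
of them. We prove that no randomized algorithm does better once $n\ge C\log^2(1/\epsilon)$. In particular, the factor $\log n$ paid by saddle-escaping methods is necessary. For deterministic algorithms the complexity is $\Theta(n\epsilon^{-3/2})$.
\end{abstract}

\section{Introduction}

We study the unconstrained problem $\min_{x\in\R^n}f(x)$, where $f(0)-\inf f\le\Delta_f$, the Hessian is $M$-Lipschitz, and its norm is at most $L\le\infty$. The goal is an $\epsilon$-approximate second-order stationary point (SOSP), that is, a point with
\begin{equation}\label{eq.sosp}
\|\nabla f(x)\|\le\epsilon,\qquad \lambda_1(\nabla^2f(x))\ge-\sqrt{M\epsilon}.
\end{equation}
Apart from $n$, the problem has two scale-free parameters,
\[
T=\Delta_f\sqrt M\,\epsilon^{-3/2},\qquad \kappa=L/\sqrt{M\epsilon}.
\]

Cubic regularization reaches \eqref{eq.sosp} in $O(T)$ iterations \cite{NP}, and this count is optimal \cite{CDHS}. The HSODM of Zhang et al.\ \cite{HSODM} also needs $O(\epsilon^{-3/2})$ iterations, each of which computes one leftmost eigenvector. What can still be improved is the cost of these eigenvectors. The inexact HSODM computes them by the Lanczos method and, assuming bounded gradients, spends $O(\epsilon^{-7/4}\log(n/\epsilon))$ Hessian-vector products in total. The methods in \cite{AABHM,CDHS18,ROW} have the same bound.

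We measure this cost with an oracle that receives a point $x$ and a direction $d$ and returns $f(x)$, $\nabla f(x)$ and $\nabla^2f(x)d$. Let $Q_{\rm rand}$ be the least number of calls with which a randomized algorithm achieves \eqref{eq.sosp} with probability at least $2/3$ for every $f$ in the class. Let $Q_{\rm det}$ be the corresponding number for deterministic algorithms.

\subsection{Our contribution}

We prove that
\begin{equation}\label{eq.main}
Q_{\rm rand}=\Theta(T\Phi),\qquad \Phi:=\min\bigl\{\sqrt\kappa\,\log n,\ (n\log^2n)^{1/3}\bigr\},\qquad Q_{\rm det}=\Theta(Tn),
\end{equation}
whenever, for an absolute constant $C$,
\begin{equation}\label{eq.range}
\kappa\ge C,\qquad T\ge\max\bigl\{C,\min\{\kappa,n^{2/3}\}\bigr\},\qquad n\ge C\log^2T .
\end{equation}
For fixed finite $L,M,\Delta_f$, the first two conditions hold for all small $\epsilon$.

First, we give a preconditioned HSODM that attains the upper bound (Theorem~\ref{thm.upper}). It needs no bound on the gradients, no control of the Ritz residual, and no skewed starting vector. It removes $\epsilon$ from the logarithm in the bound of \cite{HSODM}, and it improves that bound by a power of $1/\epsilon$ when $n\le\epsilon^{-\alpha}$ with $\alpha<3/4$.

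Second, we prove the matching lower bounds (Theorems~\ref{thm.lower} and \ref{thm.det}), which take most of the paper. A first-order stationary point (FOSP) can be found with $O(T\min\{\sqrt\kappa,n^{1/3}\})$ gradients in this range \cite{LL,CLLZ}. Hence the curvature condition in \eqref{eq.sosp} makes the problem strictly harder, and its logarithmic cost cannot be amortized over the iterations. Table~\ref{tab} compares the bounds.

\begin{table}[h]
\centering\footnotesize
\caption{Oracle calls for fixed $L,M,\Delta_f$. The FOSP lower bounds concern value and gradient queries, and \cite{Wu} takes $L=\infty$.}\label{tab}
\begin{tabular}{lll}
\toprule
Reference & Target & Oracle calls\\
\midrule
Inexact HSODM \cite{HSODM}; \cite{AABHM,CDHS18,ROW} & SOSP & $O(\epsilon^{-7/4}\log(n/\epsilon))$\\
Exact HSODM \cite{HSODM}; \cite{NP} & SOSP & $O(n\epsilon^{-3/2})$\\
Lazy Hessians \cite{DCJ,DG} & SOSP with curvature tolerance $\sqrt{n\epsilon}$ & $O(n+n^{1/2}\epsilon^{-3/2})$\\
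\cite{LL}; lower bounds \cite{Zhou,ZW,ZSS} & FOSP, large $n$ & $\Theta(\epsilon^{-7/4})$\\
\cite{ABSZ,CLLZ}; lower bound \cite{Wu} & FOSP, moderate $n$ & $\Theta(n^{1/3}\epsilon^{-3/2})$\\
\midrule
This paper, randomized & SOSP & $\Theta(\min\{\epsilon^{-7/4}\log n,\ \epsilon^{-3/2}n^{1/3}\log^{2/3}n\})$\\
This paper, deterministic & SOSP & $\Theta(n\epsilon^{-3/2})$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Related works}

Reusing a Hessian over many iterations was analyzed by Doikov, Chayti and Jaggi \cite{DCJ}. Adil et al.\ \cite{ABSZ} used an old Hessian as a preconditioner and obtained the factor $n^{1/3}$ for FOSPs, and Chen et al.\ \cite{CLLZ} removed their logarithms. Our algorithm applies this preconditioning idea to the homogenized matrix of \cite{HSODM}.

For FOSPs, Zhou \cite{Zhou} proved the deterministic lower bound $\Omega(\epsilon^{-7/4})$, and \cite{ZW,ZSS} extended it to randomized algorithms. The work closest to our lower bound is that of Wu et al.\ \cite{Wu}, who proved $\Omega(Tn^{1/3})$ for $C\log T\le n\le T^{3/2}$. Three features of our construction already appear there: a rectangular Wishart matrix with rescaled coordinates that is shared by many consecutive tasks, hidden vectors that are polynomials in this matrix, and a hierarchy of registers that orders the tasks. Tasks that hide only a FOSP cannot give an additional logarithm, because of \cite{LL,CLLZ}.

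For a single eigenvector problem, Simchowitz, El Alaoui and Recht \cite{SER17,SER18} proved lower bounds containing $\log n$, using spiked Wigner matrices and likelihood ratios. We use both tools. Their instances cannot simply be placed one after another, since a Lipschitz Hessian changes by only $O(\sqrt{M\epsilon})$ between consecutive saddles. Our main new ingredient is a saddle that is switched on by such a small change and still costs $\sqrt\kappa\log n$ calls, even after a constant fraction of the shared matrix has been queried. The conditional structure of Wishart matrices under adaptive queries comes from Braverman et al.\ \cite{BHSW}. It is known that one saddle can cost a deterministic algorithm $\Omega(n)$ calls; see \cite{DJSB}.

\subsection{Notations, assumptions, and organization of the paper}

Norms are Euclidean or operator norms, $\|\cdot\|_F$ is the Frobenius norm, and $\lambda_1$ is the smallest eigenvalue. We write $g_k=\nabla f(x_k)$ and $H_k=\nabla^2f(x_k)$. Unindexed $c,C$ are positive absolute constants that may change between occurrences.

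\begin{assumption}\label{asm}
The function $f\in C^2(\R^n)$ satisfies $f(0)-\inf f\le\Delta_f$, $\|\nabla^2f(x)\|\le L$ and $\|\nabla^2f(x)-\nabla^2f(y)\|\le M\|x-y\|$ for all $x,y$. Moreover, $n\ge3$ and $1\le\kappa\le\infty$.
\end{assumption}

Section~\ref{sec.method} describes the method and Section~\ref{sec.global} analyzes it. Section~\ref{sec.hard} constructs the hard functions, and Section~\ref{sec.lower} proves the lower bounds. The random matrix estimates are proved in the Appendix.

\section{The Rescaled Homogenized Model and a Preconditioned Method}\label{sec.method}

\subsection{Motivation of rescaling and preconditioning}

Set $r=\frac14\sqrt{\epsilon/M}$ and $\delta=Mr$. We use the homogenized matrix of \cite{HSODM} with its last coordinate measured in units of $r$:
\[
F_k=\begin{bmatrix}H_k&g_k/r\\ g_k^T/r&0\end{bmatrix},\qquad
\hat F_k=\begin{bmatrix}B_k&g_k/r\\ g_k^T/r&0\end{bmatrix}.
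\]
Here $B_k$ is a known approximation of $H_k$. With this scaling, any unit vector $w$ with $w^TF_kw\le-\delta$ gives a sufficient decrease, whether or not it is close to an eigenvector. Since $\hat F_k$ contains the exact gradient, the cost of finding $w$ with $\hat F_k$ as a preconditioner depends only on $\|H_k-B_k\|$.

\subsection{Overview of the method}

The method has two modes.
\begin{itemize}
\item \emph{Matrix-free mode}, used if $\sqrt\kappa\le(n/\log n)^{1/3}$. Take $B_k=0$ and $\Lambda=L$.
\item \emph{Lazy mode}, used otherwise. Let $\tau=\lceil(n/\log n)^{2/3}\rceil$ and $\Lambda=\tau\delta$. When $\tau$ divides $k$, form $B_k=H_k$ with $n$ calls. Otherwise keep $B_k=B_{k-1}$.
\end{itemize}
Every step in Line~\ref{l.step} has length at most $r$. So in both modes
\begin{equation}\label{eq.Lambda}
\|F_k-\hat F_k\|\le\Lambda,\qquad \Lambda\ge\delta,\qquad \sqrt{\Lambda/\delta}\,\log n=O(\Phi).
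\end{equation}

\begin{algorithm}[h]
\caption{Preconditioned HSODM}\label{alg}
\For{$k=0,1,\dots$, starting from $x_0=0$}{
\eIf{$\lambda_1(\hat F_k)<-2\Lambda$\label{l.first}}{
Let $w$ be a unit leftmost eigenvector of $\hat F_k$\;}{
Set $P_k=\hat F_k+4\Lambda I$ and $A_k=P_k^{-1/2}(F_k+\delta I)P_k^{-1/2}$\;
Run $\lceil 10\sqrt{\Lambda/\delta}\log n\rceil$ Lanczos steps on $A_k$ from a uniformly random unit vector\;
Let $y$ be the leftmost Ritz vector and $w=P_k^{-1/2}y/\|P_k^{-1/2}y\|$\label{l.last}\;}
\If{$w^TF_kw>-\delta$, and either the mode is lazy or $k\ge n$}{
Form $H_k$. If $\lambda_1(F_k)<-2\delta$, replace $w$ by a unit leftmost eigenvector of $F_k$\label{l.check}\;}
\eIf{$w^TF_kw\le-\delta$}{
Write $w=[v;t]$. Set $x_{k+1}=x_k+d_k$, where $d_k=\pm rv/\max\{\|v\|,|t|\}$ and $g_k^Td_k\le0$\label{l.step}\;}{
Find $d$ with $\|(H_k+3\delta I)d+g_k\|\le\delta r/2$ and \Return $x_k+d$\label{l.end}\;}
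}
\end{algorithm}

Line~\ref{l.end} uses $H_k$ if it has been formed. Otherwise it uses at most $C\sqrt\kappa\log(2\kappa)$ conjugate gradient steps.

\subsection{Preliminaries of the preconditioned model}

We use the following bound \cite[Theorem 4.2]{KW}. For a positive definite matrix of order $n'$, the largest Ritz value after $j$ Lanczos steps from a uniformly random start has relative error more than $\varepsilon$ with probability at most $1.648\sqrt{n'}e^{-\sqrt\varepsilon(2j-1)}$.

\begin{lemma}\label{lem.lanczos}
If $\lambda_1(F_k)\le-2\delta$, then Lines~\ref{l.first}--\ref{l.last} give $w^TF_kw\le-\delta$ with probability at least $1-n^{-3}$.
\end{lemma}
\begin{proof}
In the first branch, $w^TF_kw\le-2\Lambda+\Lambda\le-\delta$. In the second, \eqref{eq.Lambda} gives $P_k\succeq2\Lambda I$ and $F_k+\delta I\prec P_k$, so $I-A_k\succ0$. A unit leftmost eigenvector $u$ of $F_k$ satisfies $u^T(F_k+\delta I)u\le-\delta$ and $u^TP_ku\le5\Lambda$. Hence $I-A_k$ has an eigenvalue at least $1+\delta/(5\Lambda)$.

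Apply the bound above to $I-A_k$ with $\varepsilon=\delta/(6\Lambda)$. Since $(1-a/6)(1+a/5)\ge1$ for $a\in[0,1]$, we get $y^TA_ky\le0$ with the stated probability. This is the claim.
\end{proof}

\section{Global Convergence Rate}\label{sec.global}

\subsection{Analysis for the descent step}

The next lemma is the fixed-radius descent estimate of \cite{HSODM}, proved without the eigenvalue equation.

\begin{lemma}\label{lem.descent}
The step in Line~\ref{l.step} satisfies $f(x_{k+1})\le f(x_k)-Mr^3/3$.
\end{lemma}
\begin{proof}
Let $\omega=\max\{\|v\|,|t|\}\le1$. Then $g_k^Td_k=-r|g_k^Tv|/\omega\le rt\,g_k^Tv/\omega^2$, and therefore
\[
g_k^Td_k+\tfrac12d_k^TH_kd_k\le\frac{r^2}{2\omega^2}\,w^TF_kw\le-\frac{\delta r^2}2 .
\]
The Taylor remainder is at most $Mr^3/6$.
\end{proof}

\subsection{Analysis for the terminal step}

\begin{lemma}\label{lem.terminal}
If $\lambda_1(F_k)\ge-2\delta$, then Line~\ref{l.end} returns an $\epsilon$-approximate SOSP.
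\end{lemma}
\begin{proof}
We have $H_k\succeq-2\delta I$. Let $d_*=-(H_k+3\delta I)^{-1}g_k$. Testing $F_k+2\delta I\succeq0$ on $[d_*/r;1]$ gives $d_*^T(H_k+4\delta I)d_*\le2\delta r^2$, so $\|d_*\|\le r$.

In matrix-free mode, $F_k+2\delta I\succeq0$ also gives $\|g_k\|^2\le2\delta r^2(L+2\delta)$, and $H_k+3\delta I$ has condition number $O(\kappa)$. So the allotted conjugate gradient steps reach the required residual.

The residual bound yields $\|d-d_*\|\le r/2$, hence $\|d\|\le3r/2$. Consequently
\[
\|\nabla f(x_k+d)\|\le\tfrac12\delta r+3\delta\|d\|+\tfrac M2\|d\|^2\le7Mr^2\le\epsilon,\qquad
\lambda_1(\nabla^2f(x_k+d))\ge-\tfrac72\delta\ge-\sqrt{M\epsilon}.\qedhere
\]
\end{proof}

\subsection{The global convergence}

\begin{theorem}\label{thm.upper}
Under Assumption~\ref{asm}, Algorithm~\ref{alg} stops after at most $192T+1$ iterations and returns an $\epsilon$-approximate SOSP with probability at least $1-n^{-2}$. The expected number of oracle calls is $O((T+1)\Phi)$ in matrix-free mode and $O(n+T\Phi)$ in lazy mode. If $T\ge\min\{\kappa,n^{2/3}\}$, it is $O(T\Phi)$ in both modes.
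\end{theorem}
\begin{proof}
Lemma~\ref{lem.descent} allows at most $3\Delta_f/(Mr^3)=192T$ descent steps. By Lemma~\ref{lem.terminal}, a wrong output requires a failure of the Lanczos run that is not checked in Line~\ref{l.check}. This can happen only for $k<n$, so its probability is at most $n^{-2}$.

The Lanczos runs cost $O(\Phi)$ calls each, by \eqref{eq.Lambda}. In lazy mode the matrices $B_k$ cost $O(n+Tn/\tau)=O(n+T\Phi)$. Line~\ref{l.check} costs $n$ calls. Before the last iteration it is executed only after a Lanczos failure, which adds at most $n^{-2}$ expected calls per iteration. In matrix-free mode it is executed in the last iteration only if $n\le k\le192T$. The conjugate gradient steps cost $O(\Phi)$, because $\kappa\le n$ in that mode.

Finally, in lazy mode $T\ge\min\{\kappa,n^{2/3}\}$ implies $T\ge(n/\log n)^{2/3}$, and so $n\le T\Phi$.
\end{proof}

By Markov's inequality, $Q_{\rm rand}=O(T\Phi)$ under \eqref{eq.range}. Forming $H_k$ in every iteration and taking an exact leftmost eigenvector of $F_k$ gives $Q_{\rm det}=O(Tn)$.

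\section{A Family of Hard Functions}\label{sec.hard}

We now build a function whose SOSPs can be reached only by escaping $N$ saddles in order. Call a point an \emph{$\varepsilon$-point} of a function if the gradient there has norm at most $\varepsilon$ and the Hessian is $\succeq-\varepsilon I$. This property is preserved when some variables are frozen. Put $\varepsilon_0=1/500$, and fix smooth nondecreasing functions $\chi,\psi,\psi_0$ such that
\begin{itemize}
\item $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[0.9,\infty)$;
\item $\psi=0$ on $(-\infty,1/4]$ and $\psi'\ge1$ on $[1/2,1]$;
\item $\psi_0(s)=s$ on $[0,1]$, $\psi_0'\le1$, and $\psi_0$ is constant on $[2,\infty)$.
\end{itemize}
Let $\phi(s)=\psi_0(s)/s$. For symmetric $B$, the function $\phi(\|x\|^2)x^TBx$ and its first three derivatives are bounded by $C\|B\|$. Its derivative at $x$ in the direction $x$ is $2\psi_0'(\|x\|^2)x^TBx$.

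\subsection{A single saddle}

Write $\xi=(x,y)\in\R^p\times\R^{d-p}$, and let $m=2^{\ell_0}$. Let $c_0\in(0,1)$ be the absolute constant of Lemma~\ref{lem.adm} below. Symmetric matrices $A\in\R^{d\times d}$, $E\in\R^{p\times p}$ and a unit vector $\bar v\in\R^p$ are \emph{admissible} if
\begin{enumerate}
\item[(a)] $c_0I\preceq A\preceq c_0^{-1}mI$ and $\|E\|\le4$;
\item[(b)] $\xi^TA\xi+x^TEx\ge c_0\|\xi\|^2-2\ip{\bar v}x^2$ for all $\xi$;
\item[(c)] $\xi^TA\xi+x^TEx\le-c_0$ for some unit $\xi$.
\end{enumerate}
To these data we attach the functions
\begin{gather*}
q_A(\xi)=\tfrac{c_0}2\|\xi\|^2+\tfrac12\phi(\|\xi\|^2/m^2)\,\xi^T(A-c_0I)\xi,\\
G(\xi)=C_1\Bigl(q_A(\xi)+\tfrac12\phi(\|x\|^2)x^TEx-4\Bigr),\qquad
\Gamma(\xi)=\chi\Bigl(\frac{20\ip{\bar v}x^2}{c_0(1+\|x\|^2)}\Bigr).
\end{gather*}
The function $\Gamma$ indicates that the saddle of $G$ at the origin has been escaped. We say that $\xi$ \emph{hits} the saddle if $\ip{\bar v}x^2\ge c_0(1+\|x\|^2)/40$. Near any other point, $\Gamma=0$.

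\begin{lemma}\label{lem.leaf}
There are absolute constants $C_1,R\ge1$ such that, for admissible data, $m\ge R$ and $\lambda\in[0,8]$:
\begin{enumerate}
\item[(1)] every $\varepsilon_0$-point of $G-\lambda\Gamma$ with $\|\xi\|\le R$ has $\Gamma=1$;
\item[(2)] $\ip{\nabla(G-\lambda\Gamma)}\xi>\|\xi\|$ whenever $\|\xi\|>R$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first three derivatives of $\Gamma$ are bounded by a constant, and
\[
\ip{\nabla G}\xi/C_1=c_0\|\xi\|^2+\psi_0'(\|\xi\|^2/m^2)\,\xi^T(A-c_0I)\xi+\psi_0'(\|x\|^2)\,x^TEx .
\]
If $\|\xi\|\le1/2$, then $\lambda_1(\nabla^2G)\le-C_1c_0$ by (c).

If $1/2\le\|\xi\|\le m$, the right side is a convex combination of $\xi^TA\xi$ and $\xi^TA\xi+x^TEx$. If in addition $\Gamma<1$, then $\ip{\bar v}x^2\le c_0\|\xi\|^2/4$. So (a) and (b) give $\|\nabla G\|\ge C_1c_0/4$. For large $C_1$, neither conclusion is destroyed by $\lambda\Gamma$, which proves (1).

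For all $\xi$, the right side is at least $c_0\|\xi\|^2-8$. This gives (2) for large $R$.
\end{proof}

\subsection{Joining the saddles}

Take a complete binary tree with $N=2^h\ge m$ leaves, numbered from left to right. Each leaf carries data $(A,E,\bar v)$ and the functions $(G,\Gamma)$ above, all in the same variable $\xi$. The $m$ leaves below a node of height $\ell_0$ form a \emph{window} and share the same $A$.

For each height $\ell=1,\dots,h$, introduce two variables $z_\ell,z_\ell'\in\R^{n_z}$ and set
\[
w_\ell=2^{2\ell/3}+2^{\ell-|\ell-\ell_0|/3},\qquad \varrho_\ell(z)=\sqrt{w_\ell^2+\|z\|^2}.
\]
Then $w_1\le4$, $w_\ell\le4w_{\ell-1}$, and $\sum_\ell2^{-\ell}w_\ell\le C$. Also $w_\ell\ge m\,2^{2(\ell-\ell_0)/3}$ for $\ell>\ell_0$.

Each node of height $\ell\ge1$ carries two unit vectors $u,u'\in\R^{n_z}$, called \emph{keys}. Put $\mu=\ip u{z_\ell}/\varrho_\ell(z_\ell)$ and $\mu'=\ip{u'}{z'_\ell}/\varrho_\ell(z'_\ell)$. If the left and right children have functions $(G_-,\Gamma_-)$ and $(G_+,\Gamma_+)$, the node has $\Gamma=\chi(\mu')$ and
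\begin{equation}\label{eq.node}
G=(1-\chi(\mu))\bigl[G_--w_\ell(1+\mu)\Gamma_-\bigr]+\chi(\mu)\bigl[G_+-w_\ell(1+\mu')\Gamma_+-b_\ell\bigr]-w_\ell\psi(\mu).
\end{equation}
Thus finishing the left child reveals $u$, moving along $u$ switches to the right child, and finishing the right child reveals $u'$. The numbers $b_\ell$ are defined by
\[
o_0=8C_1,\qquad b_\ell=o_{\ell-1}+(2+C_1R^2/c_0)w_\ell,\qquad o_\ell=o_{\ell-1}+b_\ell+(2+\psi(1))w_\ell .
\]
Since $o_\ell\le2o_{\ell-1}+Cw_\ell$, we have $b_\ell\le o_\ell\le C2^\ell$. The hard function is
\[
f_0=G_{\rm root}+\Omega_h,\qquad \Omega_\ell:=\frac1{200}\sum_{i\le\ell}\bigl(\varrho_i(z_i)+\varrho_i(z_i')\bigr).
\]

\subsection{Properties of the construction}

In Lemmas~\ref{lem.smooth} and \ref{lem.location}, all leaves are admissible and $m\ge R$. Induction on \eqref{eq.node} shows that a node of height $\ell$ satisfies
\begin{equation}\label{eq.split}
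G=C_1\bar q+\tilde G,\qquad -o_\ell\le\tilde G\le0,
\end{equation}
where $\bar q$ is a convex combination of the functions $q_A$ of its leaves, with weights that do not depend on $\xi$.

\begin{lemma}\label{lem.smooth}
For an absolute constant $C_2\ge1$, we have $\|\nabla^2f_0\|\le C_2m$, $\|\nabla^3f_0\|\le C_2$ and $f_0(0)-\inf f_0\le C_2N$.
\end{lemma}
\begin{proof}
The last claim follows from \eqref{eq.split}, since $q_A\ge q_A(0)=0$ and $\Omega_h$ is smallest at $0$. The second and third derivatives of $\Omega_h$ are bounded.

A summand common to $G_-$ and $G_+$ passes unchanged through \eqref{eq.node}. For $\ell\le\ell_0$, let $\beta_j(\ell)$ bound the $j$-th derivative of $G-C_1q_A$ over all nodes of height $\ell$. For $\ell>\ell_0$, let it bound that of $G-C_1c_0\|\xi\|^2/2$. Passing from the first convention to the second adds at most $Cm^{3-j}$, for $0\le j\le3$. Write $\beta_j^*(\ell_0)=\beta_j(\ell_0)+Cm^{3-j}$, and $\beta_j^*=\beta_j$ at other heights.

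The $j$-th derivatives of $\mu$, $\mu'$ and $\Gamma_\pm$ are $O(w_\ell^{-j})$. The Leibniz rule gives, for $j=1,2,3$,
\[
\beta_j(\ell)\le\beta_j^*(\ell-1)+C\sum_{i<j}\beta_i^*(\ell-1)\,w_\ell^{\,i-j}+Cb_\ell w_\ell^{-j}.
\]
The first term has coefficient one because \eqref{eq.node} is a convex combination. Let $\iota=1$ for $\ell>\ell_0$ and $\iota=0$ otherwise. By \eqref{eq.split}, $\beta_0\le C(2^\ell+\iota m^3)$. We now use $w_\ell\ge2^{2\ell/3}$ and $\sum_{\ell>\ell_0}m/w_\ell\le C$. Summing the recursion for $j=1,2,3$ in turn gives
\[
\beta_1\le C(2^{\ell/3}+\iota m^2),\qquad \beta_2\le C(1+\iota m),\qquad \beta_3\le C.
\]
The removed summand has second derivative $O(m)$ and third derivative $O(1)$.
\end{proof}

\begin{lemma}\label{lem.location}
At every $\varepsilon_0$-point of $f_0$, the root has $\Gamma=1$, and hence $\mu'>1/2$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq.force}
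a\ge w_\ell\ \text{ and }\ \mu\le0.9\quad\Longrightarrow\quad\bigl\|-a\nabla\mu+\tfrac1{200}\nabla\varrho_\ell\bigr\|>\varepsilon_0 .
\end{equation}
Write $\varrho=\varrho_\ell(z_\ell)$ and $\zeta=z_\ell/\varrho$. The vector in \eqref{eq.force} is $e=-(a/\varrho)(u-\mu\zeta)+\zeta/200$, and $\ip eu=-(a/\varrho)(1-\mu^2)+\mu/200$. This is at most $-1/400$ if $\mu\le-1/2$, or if $|\mu|\le0.9$ and $a/\varrho\ge0.1$. In the remaining case $a/\varrho<0.1$, so $1-\|\zeta\|^2=w_\ell^2/\varrho^2<0.01$. Then $\ip e\zeta\ge0.99/200-0.001>1/400$. This proves \eqref{eq.force}, which applies to $\mu'$ as well.

The gradient $\nabla_\xi f_0$ is a convex combination of gradients of leaf functions $G-\lambda\Gamma$ with $\lambda\in[0,8]$. By Lemma~\ref{lem.leaf}(2), an $\varepsilon_0$-point has $\|\xi\|\le R$. It remains to prove the following claim.
\begin{quote}
For a node of height $\ell$ and $\lambda\in[0,2w_{\ell+1}]$, every $\varepsilon_0$-point of $G-\lambda\Gamma+\Omega_\ell$ with $\|\xi\|\le R$ has $\Gamma=1$.
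\end{quote}
For leaves this is Lemma~\ref{lem.leaf}(1). Let $\ell\ge1$. The functions $\bar q$ of the two children agree if $\ell\le\ell_0$. Otherwise they differ by at most $mR^2/c_0\le w_\ell R^2/c_0$. By \eqref{eq.split} and the choice of $b_\ell$, the first bracket in \eqref{eq.node} is therefore at least the second. Hence
\[
a:=-\partial G/\partial\mu\ge(1-\chi(\mu))w_\ell\Gamma_-+w_\ell\psi'(\mu).
\]

If $1/2\le\mu\le0.9$, then $a\ge w_\ell$, which \eqref{eq.force} excludes. If $\mu<1/2$, freeze $z_\ell$ and $z_\ell'$. The induction hypothesis for the left child, with $\lambda=w_\ell(1+\mu)$, gives $\Gamma_-=1$. Again $a\ge w_\ell$, which is excluded.

So $\mu>0.9$, and the induction hypothesis for the right child gives $\Gamma_+=1$. Then $-\partial(G-\lambda\Gamma)/\partial\mu'\ge w_\ell$, and \eqref{eq.force} forces $\mu'>0.9$. Thus $\Gamma=1$.
\end{proof}

Next we describe what a query can reveal. Fix a leaf $t$. The key $u$ of a node is \emph{released} at $t$ if all leaves of its left child precede $t$. The key $u'$ is released at $t$ if all leaves of the node precede $t$. A point \emph{guesses} a key if the corresponding $\mu$ or $\mu'$ is at least $1/4$ there. Let $f_0^t$ be obtained from $f_0$ by replacing all unreleased keys, and the function $\Gamma$ of leaf $t$, by zero.

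\begin{lemma}\label{lem.hide}
The function $f_0^t$ depends only on the released keys, the data of leaves before $t$, and the matrices $A,E$ of leaf $t$. It agrees with $f_0$ near every point that neither hits leaf $t$ nor guesses an unreleased key. Given the released keys, the earlier windows, and $(E,\bar v)$ for all leaves before $t$, one oracle call to $f_0^t$ can be answered with two products with $A$ and two with $E$.
\end{lemma}
\begin{proof}
Follow the path from leaf $t$ to the root, near such a point. Every node on the path has $\Gamma=0$, since leaf $t$ is not hit and the keys $u'$ on the path are unreleased. If $t$ lies below the left child, then $u$ is unreleased and \eqref{eq.node} reduces to $G=G_-$. If $t$ lies below the right child, then $u$ and all keys of the left child are released, and $u'$ drops out of \eqref{eq.node} because $\Gamma_+=0$. The same reductions hold everywhere for $f_0^t$. This proves the first two claims.

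At $\xi=(x,y)$ and in a direction $(\dot x,\dot y)$, the matrices enter the answer only through $A\xi$, $A(\dot x,\dot y)$, $Ex$ and $E\dot x$.
\end{proof}

Finally we rescale. Let $C_3=(C_2/\varepsilon_0)^3$, $b=(C_2/\varepsilon_0)\sqrt{\epsilon/M}$ and $f=(Mb^3/C_2)f_0(\cdot/b)$. By Lemma~\ref{lem.smooth}, $f$ satisfies Assumption~\ref{asm} provided that
\begin{equation}\label{eq.fit}
C_3m\le\kappa,\qquad C_3N\le T,\qquad d+2hn_z\le n.
\end{equation}
Unused coordinates are ignored. Every $\epsilon$-approximate SOSP of $f$, divided by $b$, is an $\varepsilon_0$-point of $f_0$. It therefore suffices to bound from below the cost of finding an $\varepsilon_0$-point of $f_0$.

\section{Matching Lower Bounds}\label{sec.lower}

\subsection{A random saddle}

Let $\theta=1/8$, $a_0=\theta/12$ and $\eta=(\theta/12)^2$. Fix an integer $s$ with $a_0\eta^2s/72\ge3+36/\theta$. Let $K$ be a power of two larger than a suitable absolute constant, let $D\ge K^2$ be an integer, and set
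\[
m=K^2,\qquad d=KD,\qquad p=sD .
\]
Let $W=X^TX$, where $X$ is a $(d+D+1)\times d$ standard Gaussian matrix. Let $\Pi\in\R^{d\times p}$ embed the first $p$ coordinates, and let $\Theta=\operatorname{diag}(I_p,\sqrt K\,I_{d-p})$. Define
\[
\Sigma=D\,\Pi^TW^{-1}\Pi,\qquad A=\frac{a_0}D\,\Theta W\Theta,\qquad\text{so that}\qquad \min_y\,\xi^TA\xi=a_0\,x^T\Sigma^{-1}x .
\]
In Appendix~\ref{app.adm} we fix a polynomial $\pi$ of degree at most $CK\log d$ that approximates $\lambda^{-1/2}$ on the typical spectrum of $W$. Take $\gamma\sim N(0,I_d)$ and a $p\times p$ GOE matrix $Z$ (variance $1$ off the diagonal and $2$ on it), with $W,\gamma,Z$ independent. Set
\[
v=\sqrt D\,\Pi^T\pi(W)\gamma,\qquad \bar v=v/\|v\|,\qquad E=\frac\theta2I-\frac Z{\sqrt p}-\frac\theta p\,vv^T .
\]

Given $W$, the vector $v$ is Gaussian with covariance close to $\Sigma$. The spike $vv^T$ is too weak to create an outlying eigenvalue of $E$. It becomes visible only on the directions where $A$ is small. To amplify it by a constant factor, an algorithm must in effect apply $\Sigma$ to a new vector, and that takes $\Omega(K)$ products with $W$. The next two lemmas make this precise. Their proofs are in the Appendix.

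\begin{lemma}\label{lem.adm}
For an absolute constant $c_0$, the data $(A,E,\bar v)$ are admissible with probability at least $1-Ce^{-cD}$.
\end{lemma}

\begin{lemma}\label{lem.game}
There are absolute constants $\rho,c_1>0$ with the following property. Consider an adaptive procedure whose random seed is independent of $(W,\gamma,Z)$. It first makes at most $\rho d$ products with $W$. It then runs at most $c_1K\log p$ rounds, each with one product with $W$ and one with $E$. With probability at least $0.99$, every unit vector $x$ in the span of the vectors multiplied by $E$ satisfies $\ip{\bar v}x^2\le p^{-0.2}$.
\end{lemma}

\subsection{Randomized algorithms}

\begin{theorem}\label{thm.lower}
Under \eqref{eq.range}, $Q_{\rm rand}\ge c\,T\min\{\sqrt\kappa\log n,(n\log^2n)^{1/3}\}$.
\end{theorem}
\begin{proof}
Let $c_*$ be a small absolute constant, and take the constant in \eqref{eq.range} large in terms of $c_*$. Let $K$ be the largest power of two not exceeding $c_*\min\{\sqrt\kappa,(n/\log n)^{1/3}\}$. Let $N=2^h$ be the largest power of two not exceeding $T/C_3$. Set
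\[
D=\lfloor n/(2K)\rfloor,\qquad n_z=\lfloor n/(4h)\rfloor,\qquad J=\lfloor\tfrac12c_1K\log p\rfloor .
\]
Then \eqref{eq.fit} holds, $N\ge m\ge R$, $D\ge K^2$, and $NJ\ge cT\Phi$. Draw one $W$ for each window, one pair $(\gamma,Z)$ for each leaf, and all keys uniformly from the sphere, all independently.

Suppose that an algorithm makes at most $NJ/2-1$ calls. Let it then query its output repeatedly. We define an \emph{ideal run} with phases $t=1,\dots,N$. In phase $t$, queries are answered using $f_0^t$. The phase ends after $J$ answers, or earlier if a query hits leaf $t$. In the second case the phase is \emph{short}, and the query is passed unanswered to the next phase. We consider three events.

\emph{(i) All leaves are admissible.} This fails with probability at most $CNe^{-cD}\le0.01$, because $D\ge cn^{2/3}$ and $\log T\le\sqrt n$.

\emph{(ii) No key is guessed before its release.} Until a key is released, the ideal run does not depend on it. A fixed query guesses it with probability at most $e^{-n_z/32}$. So (ii) fails with probability at most $2N(NJ+1)e^{-n_z/32}\le0.01$, because $n\ge C\log^2T$.

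\emph{(iii) At most half of the phases are short.} Fix $t$, and let $W,E$ belong to leaf $t$. We simulate the ideal run by a procedure as in Lemma~\ref{lem.game}. Its seed contains the randomness of the algorithm, all keys, all earlier windows, and the pairs $(\gamma,Z)$ of the earlier leaves in the current window.

The procedure computes the vector $v$ of each such earlier leaf exactly, with $CK\log d$ products with $W$. By Lemma~\ref{lem.hide}, it can then simulate all phases before $t$. For small $c_*$, the total number of products is at most
\[
m(CK\log d+2J)\le CK^3\log d\le\rho d .
\]
It next answers $J$ queries with $f_0^t$, using $2J$ rounds. This agrees with the ideal run until leaf $t$ is hit. If phase $t$ is short, one of these queries has $x\ne0$ and $\ip{\bar v}{x/\|x\|}^2\ge c_0/40>p^{-0.2}$. By Lemma~\ref{lem.game}, this has probability at most $0.01$. By Markov's inequality, (iii) fails with probability at most $0.02$.

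Suppose all three events occur. The ideal run then answers at least $NJ/2$ queries, including the output. By Lemma~\ref{lem.hide}, its answers are those of $f_0$. The key $u'$ of the root is never released, so $\mu'<1/4$ at the output. By Lemma~\ref{lem.location}, the output is not an $\varepsilon_0$-point.

Hence the probability that (i) holds and the algorithm succeeds is at most $0.03$. An algorithm that succeeds with probability $2/3$ on every function in the class would make this probability at least $0.66$.
\end{proof}

\subsection{Deterministic algorithms}

\begin{theorem}\label{thm.det}
Under \eqref{eq.range}, $Q_{\rm det}\ge c\,Tn$.
\end{theorem}
\begin{proof}
Keep $N$ and $n_z$. Let $m\ge R$ be a fixed power of two, $d=p=\lfloor n/2\rfloor$, and $J=\lfloor(p-1)/2\rfloor$. For any unit $\bar v$, the matrices $A=I$ and $E=-2\bar v\bar v^T$ are admissible.

Let every phase last $J$ calls, and answer phase $t$ using $f_0^t$ with $E=0$ at leaf $t$. At the end of the phase, choose its $\bar v$ orthogonal to the $x$-parts of its $J$ points and $J$ directions. The answers are then those of $f_0^t$, and leaf $t$ was not hit.

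Choose each key at its release, or at the end if it is never released, so that no earlier query guesses it. This is possible since $NJe^{-n_z/32}<1$. By Lemma~\ref{lem.hide}, all $NJ$ answers are those of $f_0$. By Lemma~\ref{lem.location}, none of the queried points is an $\varepsilon_0$-point. Treating the output as one more query completes the proof.
\end{proof}

Together with Section~\ref{sec.global}, these two theorems prove \eqref{eq.main}.

\section{Conclusion}

A preconditioned HSODM finds approximate SOSPs with the smallest possible number of oracle calls, up to a constant factor. The logarithms in its bound are inherent, and so is its use of randomness.

Our lower bounds leave open the complexity in dimensions below $C\log^2T$, and for $T<\min\{\kappa,n^{2/3}\}$, where $\epsilon$ is not small. We count oracle calls only. The lazy mode performs dense linear algebra between calls, and we make no claim that its arithmetic cost is optimal.

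\appendix
\section{Additional Proofs}

Throughout, $K$, and hence $D$ and $p$, exceeds a sufficiently large absolute constant. Note that $d\le D^{3/2}$ and $K\le\sqrt p$.

\subsection{Standard facts}

Let $X$ be a $\nu\times l$ standard Gaussian matrix, and write $\mathcal W_l(\nu)$ for the law of $X^TX$.
\begin{enumerate}
\item[(F1)] For $\nu\ge l$, all singular values of $X$ lie within $\sqrt l+t$ of $\sqrt\nu$, with probability at least $1-2e^{-t^2/2}$. A GOE matrix of order $l$ has norm at most $3\sqrt l$ with probability at least $1-Ce^{-cl}$ \cite{DS}.
\item[(F2)] For $\nu\ge l$, $\PP\bigl(s_{\min}(X)\le t(\sqrt\nu-\sqrt{l-1})\bigr)\le(Ct)^{\nu-l+1}+e^{-c\nu}$ \cite[Theorem 1.1]{RV}.
\item[(F3)] For fixed $B$, $\|BX\|\le\|B\|_F+\|B\|(\sqrt l+t)$ with probability at least $1-e^{-t^2/2}$ \cite[Propositions 10.1 and 10.3]{HMT}.
\item[(F4)] For $g\sim N(0,I_p)$, $\|B\|\le C$ and $0<t\le1$, $\PP(|g^TBg-\tr B|>tp)\le2e^{-ct^2p}$. The unit sphere of $\R^l$ has a net of at most $9^l$ points such that $\|B\|\le2\max_{a\in\text{net}}|a^TBa|$ for every symmetric $B$ \cite[Sections 4.4 and 6.2]{Ve}.
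\item[(F5)] Let $W\sim\mathcal W_l(\nu)$ with $\nu>l+1$. Then $\E W^{-1}=I/(\nu-l-1)$. If $U$ has $l'$ orthonormal columns, then $(U^TW^{-1}U)^{-1}\sim\mathcal W_{l'}(\nu-l+l')$. For a unit vector $e$, we have $W=(\varsigma e+g)(\varsigma e+g)^T+W'$. Here $\varsigma^2\sim\chi^2_\nu$, the vector $g$ is standard Gaussian on $e^\perp$, $W'\sim\mathcal W_{l-1}(\nu-1)$ acts on $e^\perp$, and the three are independent \cite[Section 3.2]{Mu}.
\end{enumerate}

\subsection{Proof of Lemma~\ref{lem.adm}}\label{app.adm}

For suitable constants $c_2,C_4$, the following event $\mathcal E$ has probability at least $1-Ce^{-cD}$:
\begin{gather*}
(c_2D/K)I\preceq W\preceq9dI,\qquad C_4^{-1}I\preceq\Sigma\preceq C_4I,\qquad |\tr\Sigma/p-1|\le0.01,\\
\text{at most $\eta p$ eigenvalues of $\Sigma^{-1}$ are below $\eta^2s/36$.}
\end{gather*}
The first property follows from (F1) and (F2). By (F5), $D\Sigma^{-1}\sim\mathcal W_p(p+D+1)$, so (F1) gives the second. Each diagonal entry of $\Sigma$ has the law $D/\chi^2_{D+2}$, which gives the third. For the last, (F1) shows that a principal submatrix of $D\Sigma^{-1}$ of order $p-\lfloor\eta p\rfloor$ is $\succeq(\eta^2p/36)I$, and interlacing applies.

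We next choose $\pi$. Let $[\lambda_-,\lambda_+]=[c_2D/K,9d]$, so that $\lambda_+/\lambda_-=O(K^2)$. Consider the ellipse with foci $\lambda_\pm$ that passes through $\lambda_-/2$. Its Bernstein parameter is $\varrho\ge1+c/K$, and inside it $\lambda^{-1/2}$ is analytic and bounded by $\sqrt{2/\lambda_-}$. By \cite[Theorem 8.2]{Tr}, the Chebyshev truncation of degree $j$ has error at most $2\sqrt{2/\lambda_-}\,\varrho^{-j}/(\varrho-1)$. So some $\pi$ of degree at most $CK\log d$ satisfies $|\lambda\pi(\lambda)^2-1|\le1/d$ on the interval.

Given $W$, we have $v\sim N(0,\tilde\Sigma)$ with $\tilde\Sigma=D\Pi^T\pi(W)^2\Pi$. On $\mathcal E$,
\begin{equation}\label{eq.tilde}
(1-1/d)\Sigma\preceq\tilde\Sigma\preceq(1+1/d)\Sigma .
\end{equation}
Let $P$ project onto the $\lfloor\eta p\rfloor$ lowest eigenvectors of $\Sigma^{-1}$. By (F1), (F4) and the independence of $Z$, the following also hold with probability at least $1-Ce^{-cD}$:
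\[
0.9p\le\|v\|^2\le1.1p,\quad v^T\Sigma^{-1}v\le1.2p,\quad \|Z\|\le3\sqrt p,\quad \|PZP\|\le\tfrac\theta4\sqrt p,\quad |\bar v^TZ\bar v|\le\tfrac\theta{20}\sqrt p .
\]
We now check the three conditions.

(a) We have $\|E\|\le4$ and $\|A\|\le9a_0K^2$. Also $\xi^TA\xi\ge a_0\|x\|^2/C_4$ and $\xi^TA\xi\ge a_0c_2\|y\|^2$. So $A\succeq cI$.

(b) Write $x=x_1+x_2$ with $x_1=Px$. By the choice of $s$,
\[
\frac{x^TZx}{\sqrt p}\le\frac\theta4\|x_1\|^2+6\|x_1\|\|x_2\|+3\|x_2\|^2\le\frac\theta2\|x_1\|^2+\Bigl(3+\frac{36}\theta\Bigr)\|x_2\|^2\le\frac\theta2\|x\|^2+\frac{a_0}2x^T\Sigma^{-1}x .
\]
Hence $\xi^TA\xi+x^TEx\ge\frac12\xi^TA\xi-\ip{\bar v}x^2$.

(c) Take $\xi=(v,y)$ with $y$ minimizing $\xi^TA\xi$. Then $\xi^TA\xi\le0.1\theta p$, so $\|\xi\|^2\le Cp$. Moreover, $v^TEv\le(0.5+0.05-0.9)\theta\|v\|^2\le-0.3\theta p$. Normalizing $\xi$ gives (c). \qed

\subsection{Products with $W$ reveal $\Sigma$ slowly}

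Let $e_1,e_2,\dots$ be at most $d/2$ orthonormal vectors. Each is determined by the earlier products $We_i$ and a seed independent of $W$. Let $\mathcal F_j$ be generated by the seed and the first $j$ products, and put $\Sigma_j=\E[\Sigma\mid\mathcal F_j]$.

\begin{lemma}\label{lem.slow}
The matrix $\Sigma_j$ is a function of $(e_i,We_i)_{i\le j}$, and $\Sigma_{j+1}-\Sigma_j$ has rank at most two. There are absolute constants $\rho\le1/4$, $c_3\le1$ and $C_5$ such that:
\begin{enumerate}
\item[(1)] With probability at least $1-Ce^{-cD}$, we have $\|\Sigma_j\|\le C_5$ for all $j$, and $\|\Sigma_{j'}-\Sigma_j\|\le1/4$ whenever $|j'-j|\le c_3K$.
\item[(2)] For each $j\le\rho d$, $\PP(\|\Sigma_j-I\|_F^2>p/4)\le0.002$.
\item[(3)] If $P$ is an $\mathcal F_j$-measurable orthogonal projector of rank at most $p^{0.7}$, then $\|P(\Sigma-\Sigma_j)P\|\le1/4$ with probability at least $1-Ce^{-cD}$.
\end{enumerate}
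\end{lemma}
\begin{proof}
Apply the decomposition in (F5) repeatedly, starting from $W_0=W$. Given $\mathcal F_j$, the remainder $W_j$ has law $\mathcal W_{d-j}(d-j+D+1)$ on $\{e_1,\dots,e_j\}^\perp$. The product with $e=e_{j+1}$ reveals exactly the pair $(\varsigma,g)$ of $W_j$. For $b\perp e_1,\dots,e_j$, block inversion gives
\[
b^TW_j^{-1}b=\ip eb^2/\varsigma^2+b'^TW_{j+1}^{-1}b',\qquad b'=b-\ip eb(e+g/\varsigma).
\]
Start from $V_0=\Pi$ and $S_0=0$. With $z=V_j^Te$, set $V_{j+1}=V_j-(e+g/\varsigma)z^T$ and $S_{j+1}=S_j+Dzz^T/\varsigma^2$. Then
\begin{equation}\label{eq.post}
\Sigma=S_j+D\,V_j^TW_j^{-1}V_j,\qquad \Sigma_j=S_j+V_j^TV_j,\qquad S_j\succeq0 .
\end{equation}
In particular $\Sigma_0=I$, and the increments are
\begin{equation}\label{eq.incr}
\Sigma_{j+1}-\Sigma_j=\Bigl(\frac{D+\|g\|^2}{\varsigma^2}-1\Bigr)zz^T-\frac{V_j^Tg\,z^T+z\,g^TV_j}\varsigma .
\end{equation}
This proves the first two assertions.

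(1) Take $C_5=2C_4$. Suppose $j$ is the first index with $\|\Sigma_j\|>C_5$, and let $a$ be a unit top eigenvector of $\Sigma_j$. Given $\mathcal F_j$, \eqref{eq.post} shows that $a^T\Sigma a$ has the law of $a^TS_ja+\|V_ja\|^2D/\chi^2_{D+2}$. It therefore exceeds $C_4$ with probability at least $1/2$. So such an index exists with probability at most $2\PP(\mathcal E^c)$.

Also $\varsigma^2\ge d/4$ at all steps, except with probability $Ce^{-cd}$. Outside these two events, \eqref{eq.incr} gives, for a fixed unit vector $a$,
\[
|a^T(\Sigma_{j+1}-\Sigma_j)a|\le\frac{C\,\Xi_j}{\sqrt d},\qquad \Xi_j:=\frac{|\varsigma^2-D-\|g\|^2|}{\sqrt d}+|\ip{b_j}g| .
\]
Here $b_j$ is the unit vector along $V_ja$, or zero if $V_ja=0$. The variable $\varsigma^2-D-\|g\|^2$ has conditional mean $2$. The Gaussian and chi-square moment generating functions thus give $\E[e^{\lambda\Xi_j}\mid\mathcal F_j]\le Ce^{C\lambda^2}$ for $0\le\lambda\le c\sqrt d$.

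Take $\lambda$ to be a small multiple of $\sqrt d/l$, and apply Markov's inequality. Over any $l$ consecutive steps, the bounds $C\Xi_j/\sqrt d$ sum to more than $1/8$ with probability at most $C^le^{-cd/l}$. For $l=\lfloor c_3K\rfloor$ we have $l\le p$ and $d/l\ge p/(sc_3)$. If $c_3$ is small, we may take a union bound over the $9^p$ net points of (F4) and over all starting indices. This proves (1).

(2) Stop the martingale $\Sigma_j$ when its norm first exceeds $C_5$. Before that time, $\|z\|^2\le C_5$ and $\E[\|V_j^Tg\|^2\mid\mathcal F_j]\le C_5p$. By \eqref{eq.incr}, each increment has expected squared Frobenius norm at most $Cp/d$. The increments are orthogonal, so the stopped martingale satisfies $\E\|\Sigma_j-I\|_F^2\le C\rho p$. For small $\rho$, Markov's inequality and (1) give (2).

(3) By \eqref{eq.post}, $\Sigma-\Sigma_j=V_j^T(DW_j^{-1}-I)V_j$. Let $U$ be an orthonormal basis of the range of $V_jP$, with $l\le p^{0.7}$ columns. Given $\mathcal F_j$, we have $(U^TW_j^{-1}U)^{-1}\sim\mathcal W_l(D+1+l)$. By (F1), $\|DU^TW_j^{-1}U-I\|\le1/(4C_5)$ except with probability $Ce^{-cD}$. Finally, $\|V_j\|^2\le C_5$ by (1).
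\end{proof}

\subsection{Proof of Lemma~\ref{lem.game}}

Let $I_*=\lfloor c_1K\log p\rfloor\le p^{0.55}$. By orthogonalizing and padding, we may assume the following. The first stage has exactly $q=\lfloor\rho d\rfloor$ products. Round $i\le I_*$ makes one product with $W$ and then multiplies $E$ by $x_i$. The vectors multiplied by $W$ are orthonormal, and so are the $x_i$.

\emph{Step 1: a simpler oracle.} A product with $E$ is equivalent to one with $Z+\theta vv^T/\sqrt p$. Let $P_i$ project onto $\{x_1,\dots,x_{i-1}\}^\perp$. By symmetry of the matrix, only the $P_i$-component of the $i$-th product is new. Given $W$, $v$ and the past, $P_iZx_i\sim N(0,P_i+x_ix_i^T)$. So the product can be simulated from
\[
y_i=g_i+\theta\alpha_iv/\sqrt p,\qquad \alpha_i:=\ip{x_i}v,\qquad g_i\sim N(0,I_p)\ \text{independent},
\]
by applying $P_i$ and adding an independent $N(0,1)$ multiple of $x_i$. We therefore assume that the procedure observes $y_i$. Let $\PP$ denote this model. Let $\PP_0$ denote the model with $y_i=g_i$, in which $v$ is independent of the whole run given $W$.

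Put
\[
\sigma=\|v\|^2/p,\qquad \bar\sigma=\tr\tilde\Sigma/p,\qquad X_i=[x_1,\dots,x_i],\qquad Y_i=[y_1,\dots,y_{i-1}]/\sqrt p,\qquad \beta_j=\ip{y_j}v/\sqrt p .
\]
For events determined before $y_i$ is drawn, together with $(W,v)$, the density of $\PP$ with respect to $\PP_0$ is
\begin{equation}\label{eq.LR}
\exp\sum_{j<i}\Bigl(\theta\alpha_j\beta_j-\tfrac12\theta^2\sigma\alpha_j^2\Bigr)\le\exp\frac{\|Y_i^Tv\|^2}{2\sigma}.
\end{equation}

\emph{Step 2: estimates under $\PP_0$.} Divide the rounds into blocks of length $\lfloor c_3K\rfloor$. Let $Y_i^{\rm new}$ consist of the columns of $Y_i$ that belong to the block of round $i$. Let $\mathcal A=\{\|\Sigma_q-I\|_F^2\le p/4\}$. This event is determined in the first stage, and its probability is at least $0.998$ in both models. Let $\mathcal G_i$ be the event
\[
\|Y_i\|\le1.1,\qquad \|Y_i^T\tilde\Sigma Y_i-\bar\sigma I\|\le p^{-0.05},\qquad \|X_i^T\tilde\Sigma Y_i^{\rm new}\|\le3 .
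\]
We claim that
\begin{equation}\label{eq.null}
\PP_0(\mathcal A\cap\mathcal E\cap\mathcal G_i^c)\le\exp(-p^{0.85}).
\end{equation}
Under $\PP_0$, the columns of $Y_i$ are Gaussian and independent of $W$. So (F1) and (F4) give the first two conditions, with failure probability at most $C9^{I_*}e^{-cp^{0.9}}$.

For the third condition, apply Lemma~\ref{lem.slow} with all $g_j$ included in the seed. Suppose the block of round $i$ begins with round $i_0+1$. On $\mathcal A$ and the event in part (1), the rank bound gives
\[
\|\Sigma_{q+i_0}\|_F\le1.5\sqrt p+C_5\sqrt{2I_*}\le1.6\sqrt p .
\]
The matrix $\Sigma_{q+i_0}$ is independent of $Y_i^{\rm new}$. By (F3), $\|\Sigma_{q+i_0}Y_i^{\rm new}\|\le1.7$ except with probability $e^{-cp}$. Now write
\[
\tilde\Sigma=\Sigma_{q+i_0}+(\Sigma_{q+i}-\Sigma_{q+i_0})+(\Sigma-\Sigma_{q+i})+(\tilde\Sigma-\Sigma).
\]
Bound the second term by part (1) and the last by \eqref{eq.tilde}. Bound the third by part (3), with $P$ projecting onto the columns of $X_i$ and $Y_i$. We obtain $\|X_i^T\tilde\Sigma Y_i^{\rm new}\|\le1.7+1.1(\frac14+\frac14+C_4/d)\le3$. This proves \eqref{eq.null}.

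\emph{Step 3: transfer to $\PP$.} Define
\[
\mathcal H=\mathcal E\cap\{|\sigma-\bar\sigma|\le p^{-0.05}\},\qquad \mathcal B_i=\{\|Y_i^Tv\|^2\le p^{0.8}\}.
\]
By (F4), $\PP(\mathcal H)\to1$ as $p\to\infty$. On $\mathcal H$, both $\sigma$ and $\bar\sigma$ lie in $[0.97,1.03]$. By \eqref{eq.LR} and \eqref{eq.null},
\begin{equation}\label{eq.t1}
\PP(\mathcal A\cap\mathcal H\cap\mathcal B_i\cap\mathcal G_i^c)\le\exp(p^{0.8}-p^{0.85}).
\end{equation}

On $\mathcal E\cap\mathcal G_i$, put $\beta=Y_i^Tv$, $B=Y_i^T\tilde\Sigma Y_i$ and
\[
\zeta_i=X_i^Tv-X_i^T\tilde\Sigma Y_iB^{-1}\beta .
\]
Under $\PP_0$, condition on $W$ and the run. Then $\beta\sim N(0,B)$, and $\zeta_i$ is an independent centered Gaussian vector with covariance $\preceq2C_4I$. On $\mathcal H\cap\mathcal B_i\cap\mathcal G_i$,
\[
\|\beta\|^2/\sigma\le(1-p^{-0.05})\,\beta^TB^{-1}\beta+Cp^{0.75}.
\]
The conditional mean of $\exp\bigl(\frac12(1-p^{-0.05})\beta^TB^{-1}\beta\bigr)$ is $p^{0.025(i-1)}$. The conditional probability of $\|\zeta_i\|>p^{0.38}$ is at most $2^{i/2}\exp(-p^{0.76}/(8C_4))$. Hence \eqref{eq.LR} gives
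\begin{equation}\label{eq.t2}
\PP\bigl(\mathcal H\cap\mathcal B_i\cap\mathcal G_i\cap\{\|\zeta_i\|>p^{0.38}\}\bigr)\le\exp\bigl(Cp^{0.75}+CI_*\log p-cp^{0.76}\bigr).
\end{equation}

Under $\PP$ we also have $\beta_j=\omega_j+\theta\sigma\alpha_j$, where the $\omega_j=\ip{g_j}v/\sqrt p$ are independent $N(0,\sigma)$ given $(W,v)$. By Markov's inequality, $\sum_{j\le I_*}\omega_j^2\le p^{0.6}$ with probability tending to one. Sum \eqref{eq.t1} and \eqref{eq.t2} over $i$. For large $p$, the following hold together with probability at least $0.99$: the event $\mathcal H$, the bound $\|\omega\|\le p^{0.3}$, and, for every $i$,
\[
\mathcal B_i\ \Longrightarrow\ \mathcal G_i\ \text{ and }\ \|\zeta_i\|\le p^{0.38}.
\]

\emph{Step 4: the recursion.} We work on this event. Let $a_i=\|X_i^Tv\|$ and $a_0'=0$, and write $a_i'=a_i$ for $i\ge1$. The event $\mathcal B_1$ holds trivially. Suppose that $\mathcal B_i$ holds, and let the block of round $i$ begin with round $i_0+1$.

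In the definition of $\zeta_i$, replacing $B^{-1}$ by $I/\bar\sigma$ changes the result by at most $Cp^{-0.05}\|\beta\|\le Cp^{0.35}$. Split $\beta$ into the part $\beta^{\rm old}$ from earlier blocks and the part $\beta^{\rm new}$ from the current block. Then
\[
a_i\le\frac{C\|\beta^{\rm old}\|+3\|\beta^{\rm new}\|}{\bar\sigma}+p^{0.38}+Cp^{0.35}\le Ca_{i_0}'+\frac{3\theta\sigma}{\bar\sigma}\,a_i+2p^{0.38}.
\]
Since $3\theta\sigma/\bar\sigma\le1/2$, we obtain $a_i\le C_6a_{i_0}'+4p^{0.38}$ for an absolute constant $C_6$. So in the $b$-th block, $a_i\le4(C_6+1)^bp^{0.38}$.

There are at most $1+2(c_1/c_3)\log p$ blocks. For small $c_1$, this gives $a_i\le p^{0.39}$. Then $\|Y_{i+1}^Tv\|\le p^{0.3}+p^{0.39}\le p^{0.4}$, so $\mathcal B_{i+1}$ holds and the induction continues. At the end,
\[
\|X_{I_*}^T\bar v\|^2\le\frac{p^{0.78}}{0.97\,p}\le p^{-0.2},
\]
which is the claim. \qed

\end{document}
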